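# The Burrows–Wheeler Transform Has O(z log n) Runs

Claude

*Autonomous unpublished manuscript*

## Abstract

Kempa and Kociumaka proved that a string of length $n$ with $z$ LZ77 phrases has $r=O(z\log^2 n)$ runs in its Burrows–Wheeler transform. We prove the optimal bound $r=O(z\log n)$. More strongly, $r=O(\gamma\log n)$, where $\gamma$ is the size of a smallest string attractor. It follows that reversing a string, editing one letter, or reordering the alphabet multiplies $r$ by $\Theta(\log n)$ in the worst case. The proof also shows that every string can be encoded in $O(\gamma\log\log n)$ machine words.

## 1. Introduction

Let $T$ be a string of length $n\ge4$. Its Burrows–Wheeler transform (BWT) lists the last letters of its sorted rotations, and $r(T)$ is the number of maximal equal-letter runs in that list. Our results also hold for the variant that first appends a unique end marker.

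Let $z(T)$ be the number of LZ77 phrases, with self-overlaps allowed. An *attractor* is a set of positions such that every nonempty substring has an occurrence containing one of them. Let $\gamma(T)$ be the smallest size of an attractor. Kempa and Prezza [KP] showed that $\gamma\le z$, and that $\gamma$ is at most a constant times the size of any grammar, collage system or bidirectional macro scheme for $T$.

### Previous results

Kempa and Kociumaka [KK] proved
$$r=O\Big(z\log z\,\max\big(1,\log\tfrac{n}{z\log z}\big)\Big)=O(z\log^2n).$$
They proved the same bound with the substring complexity $\delta\le\gamma$ in place of $z$, and showed that it is tight for $\delta$. They did not establish tightness for $z$. To our knowledge, no better bound in terms of $z$ or $\gamma$ was known.

Their theorem also gives the best known upper bounds on how much $r$ can grow when the string is modified.

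- **Reversal.** Giuliani et al. [G21] proved that the factor can be $\Omega(\log n)$ and left the gap to $O(\log^2n)$ open. The same gap appears in the 2026 study [B26, Table 1].
- **One edit.** The factor is $O(\log r\log n)$ [AFI] and can be $\Omega(\log n)$ [G21, G24].
- **Alphabet order.** The factor is $O(\log^2n)$. Finding the best order is NP-hard [BGT].

For the bijective BWT, the known bound on the number of runs is $O(z\log^2n)$ [BBK].

### New results

**Theorem 1.** For every string and every alphabet order, $r=O(\gamma\log n)$. In particular, $r=O(z\log n)$. The bijective BWT also has $O(z\log n)$ runs.

**Theorem 2.** Whenever $\log n\le k\le n/\log n$, there is a string of length $O(n)$ with $z=O(k)$ and $r=\Omega(k\log n)$.

**Theorem 3.** Let $T'$, of length $n'\ge2$, be a concatenation of $m$ pieces. Suppose each piece is a single letter, a substring of $T$, or a reversed substring of $T$. Then, for any alphabet orders on the two strings,
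$$r(T')=O\big((r(T)+m)\log n'\big).$$
The worst-case factor by which $r$ grows is $\Theta(\log n)$ for each of reversal, a single edit, and a change of alphabet order.

It is a long-standing question whether every string can be encoded in $O(\gamma)$ words of $O(\log n)$ bits; see [SB]. Known encodings use $O(\gamma\log(n/\gamma))$ words [KP], with a refinement in terms of $\delta$ [KNP]. We do not settle this question, but we come within a factor $\log\log n$.

**Theorem 4.** Every string over $\{1,\dots,n^{O(1)}\}$ can be encoded in $O(\gamma\log n\log\log n)$ bits.

### Approach

Lemma 9 uses the idea behind the r-index of Gagie, Navarro and Prezza [GNP]. They sample the text at BWT run borders. As a pattern is extended to the left, they follow one known occurrence, the *toehold*. When the toehold is preceded by the wrong letter, a sample supplies a new one. As a result, every substring has an occurrence through a sample.

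Theorem 1 goes in the opposite direction. Given any sample with that property, we follow all its toeholds under left extension. We let them vote on the letter preceding each word, and show that they are outvoted only $O(\log n)$ times per sample on average. This bounds the number of runs. Theorem 3 combines the two directions.

The telescoping of occurrence counts in (1) is the familiar light-edge argument, as used for LCP values in [KMP, KK]. Labelling a tree with few label changes is parsimony in the sense of Fitch [F]. The main new ingredient is the variational argument of Section 3, which avoids treating each length scale separately.

## 2. Setup

We work with a *text* consisting of one or more cyclic strings of total length $n$. Position arithmetic is cyclic within each string. The *tail* of position $i$ is the infinite word $T[i..\infty)$.

The BWT sorts positions by their tails and lists the preceding letters $T[i-1]$. Tails are periodic, so equal tails have equal preceding letters, and ties do not matter. Fix $d\ge1$ so large that distinct tails differ within their first $d$ letters.

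Let $N(w)$ be the number of positions whose tail starts with $w$. Call $w$ a *factor* if $N(w)>0$. For a factor $w$, put $\pi(a\mid w)=N(aw)/N(w)$. This is a probability distribution on letters $a$.

A *cover* is a set $\Gamma$ of positions such that every factor of length at least 2 equals $T[g-x..g+y)$ for some $g\in\Gamma$ and $x,y\ge1$. We will prove the following.

**Proposition 5.** A text with a cover of size $k$ has $O(k\log n)$ BWT runs.

Fix such a cover and order its elements arbitrarily. Put $L=k(1+\ln n)$.

### Slots

A *slot* is a pair $v=(w,g)$, where $w$ is a factor of length at most $d$ and $g\in\Gamma$. Write $w_v=w$, $N_v=N(w)$ and $av=(aw,g)$.

Put $(w,g)\prec(w',g')$ if $w$ is a proper prefix of $w'$, or if $w=w'$ and $g<g'$. This is the ancestor order of a rooted tree: the trie of the factors, with each node replaced by a path of $k$ slots. The counts $N_v$ do not increase down the tree. Incomparable slots have disjoint sets of occurrences.

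### Marks

A *mark* is a slot of the form $t=(T[g-\ell..g),g)$, where $0\le\ell\le d$. Its *length* is $\ell$, its *tail* is $T[g-\ell..\infty)$, and its *colour* is $a_t=T[g-\ell-1]$. Put $\pi_t=\pi(a_t\mid w_t)$.

If $\ell<d$, then $t^+=a_tt$ is the next mark with the same $g$, and $N_{t^+}=\pi_tN_t$. If $\ell=d$, then $\pi_t=1$. Telescoping for each $g$ gives
$$\sum_{t\text{ mark}}(1-\pi_t)\le\sum_{t\text{ mark}}\ln\frac1{\pi_t}\le k\ln n.\tag{1}$$

For a slot $v$, define:

- $c_v(a)$, the number of marks $s\prec v$ of colour $a$ whose tail starts with $w_v$;
- $c_v=\sum_ac_v(a)$;
- $\rho_v$, the number of $g\in\Gamma$ whose tail starts with $w_v$;
- $M_v=\sum_{s\prec v,\ s\text{ mark}}N_v/N_s$.

For a mark $t$, put $e_t=c_t(a_t)$. Thus $c_t$ marks vote at $t$, and $e_t$ of them agree with $t$.

**Lemma 6.**

(a) If $w_v$ is nonempty and $aw_v$ is a factor, then $c_v(a)\ge1$.

(b) If $t$ is a mark of length less than $d$, then $c_{t^+}=e_t+\rho_{t^+}$.

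(c) If $t\preceq u$, then $c_u\le c_t+\#\{\text{marks }s:t\preceq s\prec u\}$.

*Proof.* (a) Write $aw_v=T[g-x..g+y)$ with $g\in\Gamma$ and $x,y\ge1$. The mark of length $x-1$ at $g$ has colour $a$. Its word is a proper prefix of $w_v$, and its tail starts with $w_v$.

(b) The marks preceding $t^+$ are the $k$ marks of length zero and the marks $s^+$ with $s\prec t$ and $a_s=a_t$. The first kind contributes $\rho_{t^+}$ and the second contributes $e_t$.

(c) A mark $s\prec t$ counted in $c_u$ is also counted in $c_t$. ∎

## 3. The key lemma

Call a mark $t$ *contested* if
$$c_t\ge1,\qquad c_t\ge66M_t,\qquad e_t\le\tfrac34c_t.$$

**Lemma 7.** There are $O(L)$ contested marks.

In passing from a contested mark $t$ to $t^+$, a constant fraction of the voters is lost. This suggests the potential $\ln c_t$, but the new voters $\rho_{t^+}$ can replenish it. We therefore measure $c_t$ against a threshold, which we choose by minimising an energy.

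*Proof.* For nonnegative masses $\mu=(\mu_v)$ on the slots, define
$$\xi_u=\sum_{v\preceq u}\mu_v\Big(\frac{N_u}{N_v}\Big)^2,\qquad
\theta_u=1+64\sum_{\substack{s\prec u\\ s\text{ mark}}}\Big(\frac{N_u}{N_s}\Big)^2+\xi_u,$$
and
$$E(\mu)=\sum_v\mu_v+\sum_{t\text{ mark}}\ln^+\frac{8c_t}{\theta_t},$$
where $\ln^+x=\ln\max(1,x)$. The function $E$ is continuous on a finite-dimensional orthant, and $E(\mu)\ge\sum_v\mu_v$. It therefore has a minimiser. Fix a minimiser $\mu$.

**Step 1: the thresholds are small.** We claim that every mark $t$ satisfies
$$\xi_t\le2(M_t+c_t+1).\tag{2}$$

Let $S$ consist of all slots $v\preceq t$ and all slots $v\succ t$ with $N_v>N_t/2$. Two slots of the second kind cannot have disjoint occurrence sets. Hence $S$ is a path starting at the root.

For $v\preceq t$, let $F_v$ be the set of minimal descendants of $v$ outside $S$. These slots are pairwise incomparable, so $\sum_{f\in F_v}N_f\le N_v$.

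Each $f\in F_v$ is either incomparable with $t$, or lies below $t$ and has $N_f\le N_t/2$. In both cases $N_f\le N_v-N_t/2$. Therefore
$$\sum_{f\in F_v}\Big(\frac{N_f}{N_v}\Big)^2\le1-\frac{N_t}{2N_v}.\tag{3}$$

Take a small $\eta>0$. For every $v\preceq t$, remove mass $\Delta_v=\eta\mu_vN_t/N_v$ from $v$, and add mass $\Delta_v(N_f/N_v)^2$ to each $f\in F_v$. By (3), the total mass falls by at least
$$\sum_{v\preceq t}\Delta_v\frac{N_t}{2N_v}=\frac{\eta\,\xi_t}{2}.$$

For $u\notin S$, the threshold $\theta_u$ does not change. Indeed, if $v\prec u$, then exactly one $f\in F_v$ satisfies $f\preceq u$, and the mass added there exactly compensates for $\Delta_v$.

For $u\in S$, the threshold falls by
$$\sum_{v\preceq t,\ v\preceq u}\eta\mu_v\frac{N_t}{N_v}\Big(\frac{N_u}{N_v}\Big)^2\le\eta\,\theta_u\min\Big(1,\frac{N_t}{N_u}\Big).$$

Call a mark $u$ *active* if $8c_u\ge\theta_u$ before the change. For small $\eta$, the logarithmic terms of inactive marks remain zero. The term of an active mark $u\in S$ rises by at most $\eta\min(1,N_t/N_u)+O(\eta^2)$.

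Let $A$ be the number of active marks $u\in S$ with $u\succeq t$. Since $\mu$ is a minimiser, letting $\eta\to0$ gives
$$\xi_t/2\le M_t+A.$$

If $A>0$, let $u$ be the deepest of these $A$ marks, and let $J$ be the number of marks $s$ with $t\preceq s\prec u$. Then $A\le J+1$. Each such $s$ has $N_u/N_s>1/2$, so Lemma 6(c) gives
$$16J\le\theta_u\le8c_u\le8(c_t+J).$$
Thus $J\le c_t$, which proves (2).

Since $(N_t/N_s)^2\le N_t/N_s$ for $s\prec t$, we obtain $\theta_t\le3+66M_t+2c_t$. In particular,
$$\theta_t\le6c_t\quad\text{for every contested mark }t.\tag{4}$$

**Step 2: masses that offset the new voters.** For $g\in\Gamma$, the slots whose words are prefixes of the tail of $g$ form a root-to-leaf path $v_0,v_1,\dots$. Put mass 1 on $v_0$, and mass $1-(N_{v_j}/N_{v_{j-1}})^2$ on $v_j$ for $j\ge1$.

By induction on $j$, these masses contribute exactly 1 to the sum defining $\xi_{v_j}$. Their total is at most $1+2\ln n$, because $1-x^2\le2\ln(1/x)$.

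Adding over all $g$ gives masses $\nu$ with
$$\sum_v\nu_v\le2L,\qquad\sum_{v\preceq u}\nu_v\Big(\frac{N_u}{N_v}\Big)^2\ge\rho_u\quad\text{for every slot }u.\tag{5}$$

**Step 3: extend the minimiser one letter to the left.** Define new masses $\mu'$. On slots with the empty word, put $\mu'_v=8\nu_v$. Every other slot has the form $av$, and we put
$$\mu'_{av}=8\nu_{av}+\pi(a\mid w_v)^2\Big(\mu_v+64\cdot\mathbf 1[v\text{ is a mark and }a_v\ne a]\Big).$$
By (1) and (5),
$$\sum_v\mu'_v\le16L+\sum_v\mu_v+64\sum_{s\text{ mark}}(1-\pi_s)\le\sum_v\mu_v+80L.\tag{6}$$

Let $\theta'$ be the thresholds of $\mu'$. Consider a mark $t$ of length less than $d$, with colour $a$. For every $v\preceq t$ we have $av\preceq t^+$ and
$$\pi(a\mid w_v)^2\Big(\frac{N_{t^+}}{N_{av}}\Big)^2=\pi_t^2\Big(\frac{N_t}{N_v}\Big)^2.$$
So the transported masses $\mu_v$ contribute $\pi_t^2\xi_t$ to $\theta'_{t^+}$.

Each mark $s\prec t$ contributes at least $64\pi_t^2(N_t/N_s)^2$ more. If $a_s\ne a$, this comes from the indicator term in $\mu'_{as}$. If $a_s=a$, it comes from the mark $s^+\prec t^+$, since $N_{s^+}\le N_s$. Together with (5), this gives
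$$\theta'_{t^+}\ge\pi_t^2\theta_t+8\rho_{t^+}.$$

Now use Lemma 6(b) and the inequality $(x+p)/(y+p)\le\max(1,x/y)$, valid for $x,p\ge0$ and $y>0$:
$$\ln^+\frac{8c_{t^+}}{\theta'_{t^+}}
\le\ln^+\frac{8e_t+8\rho_{t^+}}{\pi_t^2\theta_t+8\rho_{t^+}}
\le\ln^+\frac{8e_t}{\theta_t}+2\ln\frac1{\pi_t}.\tag{7}$$

Every mark of positive length is $t^+$ for exactly one $t$. A mark $u$ of length zero has $\theta'_u\ge64c_u$, so its logarithmic term vanishes. Summing (7) and using (1) and (6),
$$E(\mu')\le\sum_v\mu_v+\sum_{t\text{ mark}}\ln^+\frac{8e_t}{\theta_t}+82L.$$
Since $E(\mu)\le E(\mu')$,
$$\sum_{t\text{ mark}}\Big(\ln^+\frac{8c_t}{\theta_t}-\ln^+\frac{8e_t}{\theta_t}\Big)\le82L.$$

Every summand is nonnegative. A contested mark has $e_t\le\frac34c_t$, and $8c_t/\theta_t\ge4/3$ by (4). Its summand is therefore at least $\ln(4/3)$. ∎

## 4. Bounding the runs

**Lemma 8.** The slots can be labelled with letters $h(v)$ so that:

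(i) every leaf is labelled with the unique letter preceding its word;

(ii) only $O(L)$ marks are *bad*, meaning $h(t)\ne a_t$;

(iii) only $O(L)$ tree edges join different labels.

*Proof.* Give letter $a$ at slot $v$ the score
$$p_v(a)=c_v(a)+88\,M_v\,\pi(a\mid w_v).$$
All scores at the root are zero. For every non-leaf slot $v$,
$$\sum_{u\text{ child of }v}p_u(a)=p_v(a)+\mathbf 1[v\text{ is a mark}]\Big(\mathbf 1[a_v=a]+88\,\pi(a\mid w_v)\Big).\tag{8}$$
For the first part of the score, this holds because a tail starting with $w_v$ continues into exactly one child. For the second part, use
$$M_u\,\pi(a\mid w_u)=N(aw_u)\sum_{s\preceq v,\ s\text{ mark}}\frac1{N_s}
\qquad\text{and}\qquad\sum_uN(aw_u)=N(aw_v).$$

Label the root arbitrarily. A child $u$ of $v$ inherits $h(v)$ unless some letter has score at least $p_u(h(v))+\frac12$ at $u$. In that case $u$ takes a letter of maximum score. Consequently,
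$$p_u(h(u))>p_u(a)-\tfrac12\quad\text{for all }u\text{ and }a.\tag{9}$$

(i) At a leaf, the preceding letter has score at least 1 by Lemma 6(a), and all other scores are zero. Apply (9).

(ii) There are $k$ marks of length zero. By (1), at most $8L$ marks have $\pi_t<7/8$. Let $t$ be any other bad mark. Then
$$p_t(h(t))\le c_t-e_t+11M_t,\qquad p_t(a_t)\ge e_t+77M_t.$$
Lemma 6(a) gives $e_t\ge1$, so (9) implies
$$c_t>2e_t-\tfrac12+66M_t\ge\tfrac32e_t+66M_t.$$
Thus $t$ is contested, and Lemma 7 applies.

(iii) Put $\Phi_v=\sum_{a\ne h(v)}p_v(a)$. Let $C_v$ count the children of $v$ whose label differs from $h(v)$. Each such change lowers that child's value of $\Phi$ by at least $\frac12$, compared with inheriting the label. Summing (8) over $a\ne h(v)$ gives
$$\tfrac12C_v+\sum_{u\text{ child of }v}\Phi_u\le\Phi_v+
\begin{cases}89&\text{if }v\text{ is a bad mark},\\88(1-\pi_v)&\text{if }v\text{ is another mark},\\0&\text{otherwise.}\end{cases}$$
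Sum over all non-leaf slots. Since $\Phi$ is nonnegative and vanishes at the root, (ii) and (1) give $\sum_vC_v=O(L)$. ∎

**Proof of Proposition 5.** Order the children of each slot alphabetically. The BWT is the left-to-right sequence of leaf labels, with the label of leaf $v$ repeated $N_v$ times.

If two consecutive leaves have different labels, the path between them contains an edge joining different labels. Every edge lies on at most two paths between consecutive leaves. Lemma 8(iii) now gives $O(L)$ runs. ∎

**Proof of Theorem 1.** View $T[0..n)$ as a cyclic string. Given a smallest attractor, let $\Gamma$ contain 0, and both $j$ and $j+1$ for each attractor position $j$.

An occurrence of a cyclic factor either crosses the boundary before position 0 or is an ordinary substring. An ordinary substring of length at least 2 has an occurrence containing an attractor position $j$, and that occurrence crosses the boundary before $j$ or before $j+1$. So $\Gamma$ is a cover of size at most $2\gamma+1$, and Proposition 5 applies. Appending an end marker increases $\gamma$ by at most one.

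The bijective BWT is the BWT of the Lyndon factors of $T$, viewed as cyclic strings. The number of distinct Lyndon factors is less than $4z$ [U]. Form a text from $T$ and one cyclic copy of each distinct Lyndon factor. Its length is at most $2n$, and adding the first position of each copy to $\Gamma$ gives a cover of size $O(z)$.

After rows with equal tails are merged, the bijective BWT is a subsequence of this text's BWT. Taking a subsequence cannot increase the number of runs. ∎

## 5. Tightness

**Proof of Theorem 2.** We use two constructions, both over growing alphabets.

*Case $k\le\sqrt n$.* Put $q=\lfloor\log_2(n/k)\rfloor$. With distinct new letters $\alpha_0,\dots,\alpha_q$, define
$$X_0=\alpha_0,\qquad X_{j+1}=\alpha_{j+1}\,0\,X_j\,1\,X_j.$$
An occurrence of $\alpha_0$ in $X_q$ has an address $\beta\in\{0,1\}^q$, where $\beta_j$ is the bit preceding the enclosing copy of $X_j$. Let $P(\beta)$ be the prefix of $X_q$ ending at that occurrence. With distinct separators, put
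$$T=X_q\,P(\beta^1)\,\#_1\cdots P(\beta^k)\,\#_k.$$
This string has length $O(k2^q)=O(n)$, and $z=O(q+k)=O(k)$.

Choose the address bits in the order $j=0,1,\dots,q-1$. For each $i$, consider the rotation starting at the last $\alpha_j$ in $P(\beta^i)$. Up to the unique letter $\#_i$, it depends only on bits already chosen. The relative order of these $k$ rotations is therefore fixed.

Choose their preceding bits $\beta^i_j$ to alternate in that order. This creates at least $k-1$ run borders among the rotations starting with $\alpha_j$. Hence $r\ge q(k-1)=\Omega(k\log n)$.

*Case $k>\sqrt n$.* Put $q=\lfloor\log_2k\rfloor$. Let $Y_q$ be the concatenation of the blocks $u\,\#_u$, over all $u\in\{0,1\}^q$ in lexicographic order. Its length is $(q+1)2^q=O(n)$. Each block after the first consists of a prefix of the previous block, a 1, a run of zeros, and a separator. So $z=O(2^q)$.

Place the separators below 0 and 1, and order them lexicographically by $u$. For a binary word $v$ with $|v|<q$, the rotations starting with $v$ followed by a separator form an interval of $2^{q-|v|}$ rows. Their preceding bits alternate. These intervals are disjoint, so $r(Y_q)\ge q2^{q-1}=\Omega(k\log n)$. ∎

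## 6. Reversal, edits and alphabet order

The next lemma adapts the primary-occurrence argument of [GNP] to a family of substrings.

**Lemma 9.** Let $P_1,\dots,P_m$ be substrings of $T$. One can select at most $2r(T)+m$ positions in these pieces so that every nonempty substring of a piece has an occurrence, inside some piece, containing a selected position.

*Proof.* Sample the positions of $T$ whose letters are first or last in their BWT runs. Suppose $au$ and $a'u$ are cyclic factors with $a\ne a'$. Then the BWT interval of $u$ contains an end of a run of $a$'s, so $au$ starts at a sampled position. Every single letter of $T$ also occurs at a sampled position.

Fix an occurrence of each piece in $T$, and sample the position just before it as well. For each sampled position, take the longest prefix of its tail that occurs inside a piece. If this prefix is nonempty, select the first position of one such occurrence.

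We prove the claim for a substring $au$ of a piece by induction on its length. If $au$ starts at a sampled position, the claim holds by construction.

Otherwise, $u$ is nonempty and is always preceded by $a$ in the cyclic string $T$. By induction, $u$ has an occurrence inside a piece containing a selected position. This occurrence cannot start the piece, since then $au$ would start at that piece's extra sample. It therefore extends to an occurrence of $au$ inside the piece. ∎

**Proof of Theorem 3.** Apply Lemma 9 to the forward pieces, and separately to the reversals of the reversed pieces. Also select the first position of every piece. The result is an attractor of $T'$ of size at most $4r(T)+2m$. Theorem 1 gives the upper bound.

Reversal and reordering need one piece, and a single edit needs at most three. The matching lower bounds for reversal and edits are those of [G21, G24, B26].

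For reordering, use $Y_q$ from Section 5, but order the separators $\#_u$ lexicographically by the reversal of $u$. For each binary $v$ with $|v|\le q$, the interval of rotations starting with $v$ followed by a separator now has at most two runs. These intervals partition the BWT, so it has $O(2^q)$ runs. The earlier order gave $\Omega(q2^q)$ runs. ∎

## 7. Encoding a string from its attractor

**Proof of Theorem 4.**

**Reduction to a binary alphabet.** Store the $\sigma\le\gamma$ distinct letters in $O(\gamma\log n)$ bits. Replace each letter by a block of $b=\lceil\log_2(\sigma+1)\rceil$ bits. Prepend a de Bruijn word of length $O(\sigma)$ containing every $b$-bit word.

The new string has an attractor of size $O(\gamma)$. Take every position of the prefix, and the first and last bits of each block at an old attractor position. Substrings of length at most $b$ occur in the prefix. A longer substring of the remaining part meets at least two blocks, so it contains an end bit of every block it meets. The old attractor then supplies the required occurrence.

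The new length is $O(n\log n)$. We may therefore assume that $T$ is binary, contains both bits, and has a cover of size $k=O(\gamma)$ whose first element is position 0. Take $d=n$, and store $n$ and $k$.

**Rounds.** Before round $\ell=0,1,\dots,n-1$, the decoder knows the windows $T[g-\ell..g+\ell)$ for all $g\in\Gamma$. By the cover property, it knows all factors of length $\ell+1$.

In round $\ell$ it learns the colours of the marks of length $\ell$, in the order of $\Gamma$. This extends the windows to the left. An identical procedure on the reversed text extends them to the right. After the last round, the decoder knows $T$. We bound the cost of the leftward procedure.

Call a mark $t$ *open* if both $0w_t$ and $1w_t$ are factors. The decoder recognises open marks and can deduce the colours of all others. The open marks form a tree $U$, in which the parent of a mark is its nearest ancestor that is a mark. When the decoder reaches an open mark, it knows the mark's parent and whether the mark is the first child of that parent to be processed.

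**Segments.** A *switch* is a first child whose colour differs from its parent's. Cut the edges of $U$ leading to switches and to non-first children. This partitions $U$ into monochromatic paths, called *segments*. We claim there are $O(L)$ segments.

The leaves of $U$ have disjoint BWT intervals, each containing a run border. So $U$ has at most $r=O(L)$ leaves, and hence $O(L)$ non-first children.

At a switch, either the switch or its parent is bad, or the label $h$ changes on the slot path between them. Each bad mark is involved in at most two switches. The paths from marks to their first children are edge-disjoint. Lemma 8 therefore bounds the number of switches by $O(L)$, proving the claim.

**Levels.** Give every mark an integer level $\lambda_t$. Marks of length zero have level $\lceil\log_2n\rceil$. Put $\lambda_{t^+}=\lambda_t$, unless $t$ is a switch, in which case put $\lambda_{t^+}=\lceil\log_2N_{t^+}\rceil$. Then $N_t\le2^{\lambda_t}$ always holds.

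At each switch, transmit the drop $D_t=\lambda_t-\lambda_{t^+}\ge0$ in unary. The drops sum to at most $k\lceil\log_2n\rceil$, so this costs $O(L)$ bits. The decoder thus knows the level of each mark when it reaches that mark.

**Locating the switches.** At the first mark of each segment, transmit its colour and a bit saying whether its last mark has a switch $t$ as a child. If so, also transmit $\lambda_t$ and the number $j$ of marks in the segment with level $\lambda_t$. Use a self-delimiting code of $O(1+\log(j+1))$ bits for $j$.

The decoder recognises $t$ as the $(j+1)$-st mark of that level along the path of first children. It can therefore determine every colour.

It remains to bound the cost of the numbers $j$. Each of the $j$ marks $s$ has $a_s\ne a_t$ and $s\prec t$. Hence
$$1-\pi_s\ge\frac{N(a_tw_s)}{N_s}\ge\frac{N_{t^+}}{2^{\lambda_t}}>2^{-D_t-1}.$$
It follows that
$$\log_2(j+1)\le D_t+\log_2\big(1+j2^{-D_t}\big)\le D_t+4\sum_{s\text{ in the segment}}(1-\pi_s).$$
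The segments are disjoint, so by (1) these costs sum to $O(L)$.

Finally, each of the $O(L)$ transmitted levels costs $O(\log\log n)$ bits. The total is $O(\gamma\log n\log\log n)$ bits. ∎

The transmitted levels are the only part of this code not bounded by $O(\gamma\log n)$ bits. Whether the factor $\log\log n$ can be removed remains open.
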